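\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\hop}{\mathrm{hop}}
\newcommand{\foot}{\mathrm{foot}}

\title{Tight Bounds for Steiner Point Removal\\ with Few Steiner Points or with Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a graph with edge lengths and $k$ terminals, the Steiner Point Removal problem asks for a minor on the terminals that preserves their distances up to a small stretch. The problem has two standard relaxations: the minor may keep some non-terminals, or it may be random. We settle both for general graphs.

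First, for every $1\le q\le\sqrt{\log k}$ there is a minor with $O(k^{1+1/q})$ vertices and stretch $O(q)$. This trade-off is optimal up to the constant in the stretch. Earlier constructions with stretch $o(\log k)$ had more than $k^2$ vertices. Second, there is a random minor on the terminals alone in which every pair has expected stretch $O(\sqrt{\log k})$. This improves the $O(\log k)$ bound of Englert et al., and it is also optimal. In particular, the $\Omega(\sqrt{\log k})$ lower bound of Chandrasekaran, Chekuri, Chen and Zhu is matched as soon as either $k^{1+o(1)}$ vertices or randomness is allowed.
\end{abstract}

\section{Introduction}\label{sec:intro}

How small can a minor of a graph be if it must approximate the distances among a given set of vertices? We begin with the definitions. Let $G=(V,E)$ be an undirected graph with positive edge lengths $\ell$ and shortest-path distance $d_G$. Let $T\subseteq V$ be a set of $k$ \emph{terminals}. The other vertices are \emph{Steiner points}.

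A \emph{terminal minor} of $G$ is a graph $H$ with nonnegative edge lengths and the following properties. Its vertices correspond to disjoint connected subsets of $V$, called branch sets. Every terminal lies in its own branch set. Adjacent vertices of $H$ have adjacent branch sets. Finally, $d_H(s,t)\ge d_G(s,t)$ for all $s,t\in T$. The minor has \emph{stretch} $\alpha$ if
\[
d_H(s,t)\le \alpha\cdot d_G(s,t)\qquad\text{for all }s,t\in T.
\]
A random terminal minor has \emph{expected stretch} $\alpha$ if the same holds with $\E[d_H(s,t)]$ on the left. A \emph{$T$-minor} is a terminal minor with vertex set $T$. The Steiner Point Removal problem (SPR) asks for a $T$-minor of small stretch.

Gupta \cite{Gup01} introduced SPR and obtained stretch $8$ for trees, which is optimal \cite{CXKR06}. Constant stretch is possible in every proper minor-closed family \cite{CCLMST24}. For general graphs the works \cite{KKN15,Che18} led to Filtser's bound of $O(\log k)$ \cite{Fil18}. Chen and Tan \cite{CT24a} proved a lower bound of $\Omega(\sqrt{\log k/\log\log k})$, and Chandrasekaran, Chekuri, Chen and Zhu \cite{CCCZ26} raised it to $\Omega(\sqrt{\log k})$.

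Two relaxations of SPR have been studied alongside it. The first allows the minor to keep Steiner points; such minors are known as distance-approximating minors. Krauthgamer, Nguyen and Zondiner \cite{KNZ14} achieved stretch $1$ with $O(k^4)$ vertices. Cheung, Goranci and Henzinger \cite{CGH16} asked for the trade-off between size and stretch. They achieved stretch $2q-1$ with $O(k^{2+2/q})$ vertices, and they showed how to turn lower bounds for SPR into superlinear lower bounds on the size. The exponent $2$ arises because these constructions overlay at least $k$ shortest paths, any two of which may cross. Chang and Conroy \cite{CC25} overcame this quadratic barrier for minor-free graphs. We overcome it for all graphs.

\begin{theorem}\label{thm:size}
For every $1\le q\le\sqrt{\log k}$, every graph with $k$ terminals has a terminal minor with $O(k^{1+1/q})$ vertices and stretch $O(q)$. The minor is obtained from a subgraph by suppressing vertices of degree two.
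\end{theorem}

Thus $O(k^{1+\varepsilon})$ vertices suffice for constant stretch, and $k^{1+o(1)}$ vertices suffice for stretch $O(\sqrt{\log k})$. The bounds do not depend on the edge lengths.

The second relaxation allows randomness. Englert, Gupta, Krauthgamer, R\"acke, Talgam-Cohen and Talwar \cite{EGKRTT14} constructed a random $T$-minor with expected stretch $O(\log k)$.

\begin{theorem}\label{thm:random}
Every graph with $k$ terminals has a random $T$-minor with expected stretch $O(\sqrt{\log k})$.
\end{theorem}

Both theorems are tight, even if the two relaxations are combined.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that for all large $k$ and all $1\le\alpha\le c\sqrt{\log k}$, some graph with $k$ terminals has the following property. Every random terminal minor with expected stretch $\alpha$ has more than $k^{1+c/\alpha}$ vertices with positive probability.
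\end{theorem}

We do not settle whether a single $T$-minor can always achieve stretch $O(\sqrt{\log k})$. Our results do restrict how a better lower bound for SPR could be proved. The argument would have to fail when $k^{1+o(1)}$ vertices are allowed, and it could not average over a fixed distribution of terminal pairs.

At a single distance scale, the proof of Theorem~\ref{thm:size} follows the spanner of Miller, Peng, Vladu and Xu \cite{MPVX15}. It takes a shortest-path tree in each cluster of a sparse partition, and one path for each pair of nearby clusters. The difficulty is that trees of different scales can cross quadratically often. We stop the tree paths at a hierarchy of hitting sets among the paths built earlier, and let only one path per tree continue from each stop. This adds $O(q)$ to the stretch. The idea of rerouting to avoid crossings appears in \cite{CC25}, where it relies on path separators.

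For Theorem~\ref{thm:random} we grow clusters from random samples whose sizes increase by a factor of $2^{\Theta(\sqrt{\log k})}$ in each step. Few recently started clusters compete for any vertex, so they cut a short path $O(\sqrt{\log k})$ times in expectation. Clusters started long ago may cut it far more often, and we do not pay for these cuts. Such clusters are few in total. A greedy spanner on them \cite{ADDJS93} is therefore so sparse that well-separated paths realize it for almost all pairs, and we contract these paths.

Section~\ref{sec:small} proves Theorem~\ref{thm:size}. Sections~\ref{sec:partition}--\ref{sec:stretch} prove Theorem~\ref{thm:random}. Section~\ref{sec:tight} proves Theorem~\ref{thm:lower} by combining the arguments of \cite{CT24a,CCCZ26} with a counting argument over cubic graphs.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the logarithm to base $2$, and $\Ball(x,r)$ for the set of vertices within distance $r$ of $x$. For the upper bounds we assume that $G$ is connected and that $k$ is large. We use the following known facts.

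\begin{lemma}[\cite{KNZ14}]\label{lem:knz}
Every graph with $k$ terminals has a terminal minor with stretch $1$ and $O(k^4)$ vertices.
\end{lemma}

\begin{lemma}[see \cite{ADDJS93}]\label{lem:girth}
A graph on $N$ vertices with no cycle of at most $2m$ edges has at most $2N^{1+1/m}$ edges.
\end{lemma}

By Lemma~\ref{lem:knz} we may assume in both upper bounds that $G$ has $n=O(k^4)$ vertices. By breaking ties lexicographically, we fix a \emph{canonical} shortest path between every two vertices so that subpaths of canonical paths are canonical. The intersection of two canonical paths is then empty or a subpath of both.

The next lemma is the exponential clustering of Miller, Peng and Xu \cite{MPX13}, with the analysis of \cite{MPVX15,Fil20}.

\begin{lemma}\label{lem:mpx}
Let $\emptyset\ne A\subseteq T$, $\Delta>0$, $q\ge1$ and $M:=\lceil k^{1/q}\ln(4n)\rceil$. There is a map $c:V\to A$, whose fibers we call classes, such that:
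\begin{enumerate}
\item the canonical path from $v$ to $c(v)$ lies in the class of $v$, for every $v\in V$;
\item $d_G(a,c(a))\le 36q\Delta$ for every $a\in A$;
\item every ball of radius $6\Delta$ meets at most $M$ classes.
\end{enumerate}
\end{lemma}
\begin{proof}
Give each $a\in A$ an independent exponential shift $\xi_a$ with mean $12q\Delta/\ln k$. Let $c(v)$ minimize the value $d_G(v,a)-\xi_a$. Item 1 follows from the triangle inequality. With probability at least $1-k^{-2}$ all shifts are at most $36q\Delta$, which gives item 2.

If the class of center $a$ meets $\Ball(v,6\Delta)$, then the value of $a$ at $v$ is within $12\Delta$ of the minimum. Condition on the set of the $M$ best centers at $v$ and on the next best value. By memorylessness, each of these $M$ centers independently beats that value by more than $12\Delta$ with probability at least $k^{-1/q}$. So item 3 fails at $v$ with probability at most $(1-k^{-1/q})^M\le 1/(4n)$. A union bound finishes the proof.
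\end{proof}

\section{The Small Minor}\label{sec:small}

Fix $1\le q\le4\sqrt{\log k}$. We build a subgraph of $G$ that has stretch $O(q)$ on $T$ and few vertices of degree at least three. Let $M$ be as in Lemma~\ref{lem:mpx}, and set
\[
\Lambda:=\lceil\log(100qn^2)\rceil,\qquad b:=\lceil160\,q\Lambda M\ln(2n)\rceil .
\]

We start with the usual hierarchy of nets. Scale the lengths so that all terminal distances exceed $1$. Let $T_0:=T$, and let $T_j$ be a maximal subset of $T_{j-1}$ with pairwise distances greater than $2^j$. A \emph{$j$-pair} consists of two distinct points of $T_j$ at distance at most $5\cdot2^j$. Let $A_j$ be the set of terminals that belong to a $j$-pair.

\begin{proposition}\label{prop:nets}
We have $\sum_j|A_j|\le8k$. Moreover, suppose that a subgraph joins every $i$-pair by a path of length $O(q2^i)$, for all $i\le j$. Then it joins any two terminals at distance at most $2^j$ by a path of length $O(q2^j)$.
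\end{proposition}
\begin{proof}
Choose a partner in a $j$-pair for each point of $A_j\cap T_{j+4}$. These points are more than $16\cdot2^j$ apart, so the partners are distinct and lie outside $T_{j+4}$. Hence $|A_j|\le2|T_j\setminus T_{j+4}|$, and these bounds sum to at most $8k$.

Every point of $T_i\setminus T_{i+1}$ forms an $i$-pair with a point of $T_{i+1}$ at distance at most $2^{i+1}$. Following such pairs takes any terminal to a point of $T_j$ within distance $2^{j+1}$. For two terminals at distance at most $2^j$, the points reached are equal or form a $j$-pair. The lengths add up geometrically.
\end{proof}

\subsection{The construction}

We build increasing subgraphs $S_j$, starting from $S_j:=(T,\emptyset)$ for $j<0$. If $A_j=\emptyset$, then $S_j:=S_{j-1}$ and nothing happens at scale $j$. Otherwise let $\Delta:=2^j$. We will choose a set of directed canonical paths of length at most $36q\Delta$, called the \emph{legs} of scale $j$. Each leg starts at a vertex of $S_{j-1}$. We trim the legs and add them to $S_{j-1}$ to get $S_j$.

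\paragraph{Trimming.} Call the components of $S_{j-\Lambda}$ \emph{old}. Their edges have length at most $36q2^{j-\Lambda}$, so each has diameter at most $\Delta/n$. To trim a leg, walk along it, and at every vertex of an old component jump to the last vertex of the leg in that component. The subpaths walked between jumps are the \emph{runs} of the leg, and their vertices are \emph{kept}. We allow runs with one vertex, so both ends of the leg are kept. Only the runs are added to $S_j$.

The interior vertices of a run avoid $S_{j-\Lambda}$. Any two kept vertices $x,y$ of a leg satisfy
\begin{equation}\label{eq:trim}
d_{S_j}(x,y)\le d_G(x,y)+\Delta .
\end{equation}
In particular, every component of $S_j$ contains a terminal.

\paragraph{Wires.} Apply Lemma~\ref{lem:mpx} to $A_j$ and $\Delta$. For every two classes that are joined by a $j$-pair, choose one such pair and make its canonical path a leg. We call these legs \emph{wires}. By item 3 of Lemma~\ref{lem:mpx}, there are at most $M|A_j|$ wires, and any set of diameter at most $\Delta$ meets at most $M^2$ of them.

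\paragraph{Pieces.} For a center $c$, let $F_c$ be the union of the canonical paths to $c$ from the points of $A_j$ in its class. The graphs $F_c$ are disjoint trees whose leaves lie in $A_j$. The \emph{pieces} of scale $j$ are the following vertex sets.
\begin{itemize}
\item Every old component that meets a wire or a tree $F_c$ is a piece.
\item For every leg of a scale $i$ with $j-\Lambda<i<j$, we split its kept vertices into at most $20q$ sets of diameter at most $\Delta$ in $G$. Each set is a piece.
\end{itemize}
Every piece has diameter at most $\Delta$ in $G$ and, by \eqref{eq:trim}, at most $2\Delta$ in $S_{j-1}$. Let $X_j$ be the number of pieces, and let $m_c$ be the number that meet $F_c$. A piece meets at most $M$ classes, so $\sum_cm_c\le MX_j$.

\paragraph{Tree legs.} Fix a center $c$. The \emph{starts} of level $0$ are the points of $A_j$ in $F_c$. Suppose that the starts of level $l$ have been defined. For each of them, list the pieces met by its path to $c$ in order of first meeting, with ties broken arbitrarily.

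Choose a family $\mathcal Y$ of pieces that contains one of the first $b^{l+1}$ entries of every list with at least $b^{l+1}$ entries. There are at most $n$ lists, so random sampling gives such a family with
\[
|\mathcal Y|\le 2m_c\ln(2n)/b^{l+1}.
\]
If no list is that long, take $\mathcal Y=\emptyset$. The leg of a start follows its path towards $c$ and stops at the first vertex that lies in a piece of $\mathcal Y$, or at $c$ if there is none. Apart from its last vertex, this leg meets fewer than $b^{l+1}$ pieces. For each $Y\in\mathcal Y$, a vertex of $Y\cap F_c$ closest to $c$ becomes a start of level $l+1$.

The process ends once $b^{l+1}>m_c$. Each scale has at most $n^2$ legs, so $m_c=k^{O(1)}$. Since $b\ge k^{1/q}$, there are $O(q)$ levels. This completes the construction of $S_j$. Let $S:=\bigcup_jS_j$.

\subsection{Stretch and size}

\begin{lemma}\label{lem:smallstretch}
Any two terminals at distance at most $2^j$ in $G$ are at distance $O(q2^j)$ in $S_j$.
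\end{lemma}
\begin{proof}
Let $a\in A_j$ and $c=c(a)$. Follow the level-$0$ leg of $a$. If it stops in a piece $Y\in\mathcal Y$, move within $S_{j-1}$ to the start chosen for $Y$, and continue with the leg of that start. Such a move costs at most $2\Delta$ and does not increase the $d_G$-distance to $c$. After $O(q)$ levels we reach $c$. By \eqref{eq:trim},
\[
d_{S_j}(a,c)\le d_G(a,c)+O(q)\cdot3\Delta=O(q\Delta).
\]
So any two points of $A_j$ in one class are at distance $O(q\Delta)$ in $S_j$. The same holds for every $j$-pair, by passing through the wire between its two classes if they differ. Now apply Proposition~\ref{prop:nets}.
\end{proof}

\begin{lemma}\label{lem:legs}
Over all scales, the number of legs is $L=O(Mk)$ and the number of pieces is $X=O(q\Lambda Mk)$.
\end{lemma}
\begin{proof}
Let $\nu_j$ be the number of components of $S_j$. Every component contains a terminal, so $\nu_j$ is nonincreasing and at most $k$.

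Consider an old component $K$ that is a piece of scale $j$. It lies within distance $36q\Delta$ of a point of some $j$-pair. It cannot contain both points of that pair, since they are more than $\Delta$ apart. So some terminal in $K$ is within distance $42q\Delta\le2^{j+\Lambda}$ of a terminal outside $K$. By Lemma~\ref{lem:smallstretch}, $K$ is joined to another old component in $S_{j+\Lambda}$. Hence at most $2(\nu_{j-\Lambda}-\nu_{j+\Lambda})$ old components are pieces of scale $j$. These bounds sum to at most $4\Lambda k$.

Each leg contributes at most $20q$ pieces to each of fewer than $\Lambda$ scales. Therefore $X\le4\Lambda k+20q\Lambda L$. On the other hand, counting wires and starts gives
\[
L\le(M+1)\sum_j|A_j|+\frac{4M\ln(2n)}{b}\,X\le16Mk+\frac{X}{40q\Lambda}\le17Mk+\frac L2 .
\]
Only finitely many $A_j$ are nonempty, so $L$ is finite and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:branch}
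At most $kM^3\log^{O(1)}k$ vertices have degree at least three in $S$.
\end{lemma}
\begin{proof}
An \emph{incidence} consists of a leg and a piece of the same scale that share a vertex other than the last vertex of the leg. Wires are in at most $M^2X$ incidences. Legs of level $0$ are in at most $8kb$. For each $l\ge1$, the level-$l$ legs of a center $c$ are in at most $2m_cb\ln(2n)$. By Lemma~\ref{lem:legs}, the number $I$ of incidences satisfies
\[
I=O\big(M^2X+kb+qbMX\log n\big)=kM^3\log^{O(1)}k .
\]
There are at most $2L+I$ runs, so $O(L+I)$ vertices are ends of runs.

Let $v$ be any other vertex of degree at least three. Then $v$ is interior to two runs that use different pairs of edges at $v$. So $v$ is an end of the intersection of the two corresponding legs, and each pair of legs accounts for at most two such vertices. Let $i\le j$ be the scales of these legs. Since $v$ avoids $S_{j-\Lambda}$, we have $i>j-\Lambda$. There are three cases.

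If $i<j$, then the leg of scale $j$ is incident to a piece of the other leg. There are at most $I$ such pairs.

If $i=j$ and one leg is a wire, there are $O(qM^2L)$ such pairs, because a leg is covered by $O(q)$ sets of diameter at most $\Delta$.

If $i=j$ and both are tree legs, then $v$ has degree at least three in a tree $F_c$. There are at most $|A_j|$ such vertices at scale $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Build $S$ with $4q$ in place of $q$. Repeatedly delete non-terminal leaves and suppress non-terminals of degree two, adding the lengths of merged edges and keeping the shortest of any parallel edges. Terminal distances do not change, so the stretch is $O(q)$ by Lemma~\ref{lem:smallstretch}. By Lemma~\ref{lem:branch}, at most $k^{1+3/(4q)}\log^{O(1)}k$ vertices remain. This is $O(k^{1+1/q})$ because $k^{1/(4q)}\ge2^{\sqrt{\log k}/4}$.
\end{proof}

\section{The Random Partition}\label{sec:partition}

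We turn to Theorem~\ref{thm:random}. Vertices whose distances to $T$ agree up to a factor of two will be treated together. The next definition records what we need about such a set of vertices.

A \emph{band} is a graph $\Gamma$ on at most $n$ vertices with edge lengths in $(0,1]$, together with a $1$-Lipschitz height function $h:V(\Gamma)\to[0,1]$ and a set of vertices called \emph{feet}. Every vertex $x$ that is not a foot has a neighbor $\pi(x)$, its \emph{parent}, with
\[
h(x)=h(\pi(x))+\ell(x,\pi(x)).
\]
Following parents from $x$ leads to a foot, denoted $\foot(x)$, along a path of length at most $1$.

Given a partition of $V(\Gamma)$ and a path $P$, contract every part to a vertex. We write $\hop(P)$ for the number of edges on a shortest route between the ends of $P$ in the contracted graph. This route need not follow $P$.

\begin{lemma}\label{lem:band}
Let $\mu$ be a probability distribution on paths of length at most $1$ in a band $\Gamma$. There is a partition of $V(\Gamma)$ with $\E_{P\sim\mu}[\hop(P)]=O(\sqrt{\log n})$ in which every part contains a foot and induces a connected subgraph of diameter $O(1)$.
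\end{lemma}

In this section we construct a random partition of $\Gamma$ into \emph{cells}. In Section~\ref{sec:stretch} we modify it to prove Lemma~\ref{lem:band}. Distances $d$ and balls refer to $\Gamma$. Set
\[
\lambda:=\big\lceil5\sqrt{\log n}\,\big\rceil,\qquad\beta:=2^\lambda .
\]

\paragraph{Samples.} Let $\nu$ be the average of the uniform distribution on $V(\Gamma)$ and the distribution of the first vertex of $P\sim\mu$. Draw independent samples from $\nu$. For $1\le i\le\lambda$, let $A_i$ be the set of the first $\beta^i$ samples, and let $A_i:=\emptyset$ for $i\le0$. There are at most $n^2$ distinct balls. By the Chernoff bound we can fix the samples so that every ball $U$ and every $i\le\lambda$ satisfy
\begin{equation}\label{eq:samples}
|A_i\cap U|\le6\beta^i\nu(U)+4\log n,\qquad\text{and}\qquad A_i\cap U=\emptyset\ \Longrightarrow\ \nu(U)\le4\beta^{-i}\ln n .
\end{equation}
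Since $\beta^\lambda\ge n^{25}$, this gives $A_\lambda=V(\Gamma)$.

\paragraph{Steps.} We cover the vertices in steps $i=1,\dots,\lambda$. There are two kinds of cells. A \emph{root cell} may grow in the step of its birth and in the next ten steps. A \emph{relay cell} never changes after the step of its birth.

Let $\Gamma_i$ be the subgraph induced by the vertices that are uncovered at the start of step $i$, and let $d_i$ be its distance function. We maintain the invariant that the parent of an uncovered vertex is uncovered. Thus $d_i(x,\foot(x))\le1$ for all $x$ in $\Gamma_i$. Step $i$ uses the following \emph{sources}, each of which is a set of vertices of $\Gamma_i$.
\begin{enumerate}
\item For each root cell born in steps $i-10,\dots,i-1$, the set of its uncovered neighbors is a source if it is nonempty.
\item Each distinct set $\{\foot(y)\}$ with $y\in A_i$ uncovered is a source.
\item Call the sources of types 1 and 2 \emph{young}. Consider the uncovered vertices that have a covered neighbor and are at $d_i$-distance more than $3$ from every young source. Choose a maximal set $Q_i$ of them with pairwise $d_i$-distances more than $3$. For each $y\in Q_i$, the set $\{\foot(y)\}$ is a source.
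\end{enumerate}
Each source $S$ receives an independent shift $\xi_S\in[0,1]$ with $\Pr[\xi_S>s]=(1-s)^\lambda$. Its \emph{value} at $x$ is $d_i(S,x)-\xi_S$. Let $f_i(x)$ be the least value at $x$. If it is finite, the source that attains it \emph{wins} at $x$. Ties have probability zero.

Draw $\zeta_i$ uniformly from $[5,6]$. Step $i$ covers every vertex $x$ of $\Gamma_i$ with
\begin{equation}\label{eq:cover}
f_i(x)\le h(x)+\zeta_i ,
\end{equation}
and gives it to the source that wins at $x$. Vertices given to a source of type 1 join the corresponding root cell. The vertices given to a source of type 2, if any, form a new root cell. Those given to a source of type 3 form a new relay cell.

If $x$ is in $\Gamma_i$ and $\pi(x)$ satisfies \eqref{eq:cover}, then so does $x$. Indeed, from $\pi(x)$ to $x$ the height increases by the length of the edge, and $f_i$ increases by at most as much. So the invariant is preserved.

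\section{Properties of the partition}\label{sec:properties}

Let $\tau(x)$ be the step in which $x$ is covered. We first collect the properties that hold for every outcome of the random choices.

\begin{proposition}\label{prop:cells}
The cells satisfy the following.
\begin{enumerate}
\item Every cell has a spanning tree of depth at most $100$, measured by length, that is rooted at a foot.
\item Every $y\in A_i$ has $\tau(y)\le i$, and all $x,y$ satisfy $\tau(x)\le\tau(y)+\lceil d(x,y)\rceil$.
\item If $\tau(x)\ge i$ and $r$ is a positive integer, then $\nu(\Ball(x,r))\le4\beta^{r+1-i}\ln n$.
\item At most $\beta^i$ root cells are born in step $i$. Every relay cell born in step $i$ can be assigned a root cell, its \emph{origin}, that is born in a step $i_0\le i-11$ and is at most $i-i_0$ hops away.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $x$ is given to $S$ in step $i$. Then $d_i(S,x)\le8$ by \eqref{eq:cover}. Along a shortest path from $x$ to $S$ in $\Gamma_i$, the source $S$ keeps winning, and $f_i$ falls at least as fast as $h$. So the whole path is given to $S$. Thus a new cell has a spanning tree of depth at most $8$ rooted at a foot. Each of the ten later steps adds at most $9$ to the depth. This proves item 1.

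An uncovered $y\in A_i$ has $f_i(y)\le1$, so it is covered in step $i$. An uncovered vertex $w$ with a covered neighbor has $f_i(w)\le4$, by the maximality of $Q_i$. So step $i$ covers everything within $d_i$-distance $1$ of $w$. Now take a shortest path from a covered vertex $y$ to $x$, and consider the vertex that follows the last covered one. In each step, either $x$ is covered or this vertex advances by more than $1$. This proves item 2.

If $\tau(x)\ge i$, then item 2 shows that $A_{i-r-1}$ misses $\Ball(x,r)$. Item 3 follows from \eqref{eq:samples}.

The first claim of item 4 holds because $|A_i|\le\beta^i$. For the second, let $y\in Q_i$. Its own source has value at most $1$ at $y$. Every other source is at $d_i$-distance more than $2$ from $y$, and so has value more than $1$. Hence the relay cell of $y$ contains $y$ and is adjacent to the cell of a covered neighbor of $y$. Since $y$ lies in no young source, that cell is an earlier relay cell or a root cell born by step $i-11$. Repeating this argument leads to the origin.
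\end{proof}

Next we record two properties of the shifts.

\begin{lemma}\label{lem:shifts}
Let $a_1,\dots,a_N$ be real numbers, and consider the values $a_s-\xi_s$ for independent shifts distributed as above.
\begin{enumerate}
\item For every $\eta>0$, the two least values differ by at most $\eta$ with probability at most $\eta\lambda N^{1/\lambda}$.
\item Let $0<\sigma<1$ and let $t$ be a positive integer. The probability that all shifts are at most $1-\sigma$ and more than $t$ values lie within $\sigma/\lambda$ of the least is at most $(3/4)^t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F(u):=\Pr[\xi_s>u]$. The density of $\xi_s$ at $u$ is at most $\lambda F(u)^{1-1/\lambda}$. Given the other shifts, $s$ has the least value exactly when $\xi_s$ exceeds a threshold $\theta_s$. Let $p_s:=\E[F(\theta_s)]$, so that $\sum_sp_s=1$. By concavity,
\[
\sum_s\Pr[\theta_s<\xi_s\le\theta_s+\eta]\le\eta\lambda\sum_s\E\big[F(\theta_s)^{1-1/\lambda}\big]\le\eta\lambda\sum_sp_s^{1-1/\lambda}\le\eta\lambda N^{1/\lambda}.
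\]

For item 2, condition on the set of indices of the $t$ least values and on the next value $v$. The shifts of these $t$ indices are independent, each conditioned on $\xi_s>a_s-v$. If $a_s-v>1-\sigma$ for one of them, the event cannot occur. Otherwise each shift exceeds $a_s-v+\sigma/\lambda$ with probability at least $(1-1/\lambda)^\lambda\ge1/4$. The event requires that none of them does.
\end{proof}

The first property shows that root cells cut few edges.

\begin{lemma}\label{lem:rootcuts}
The ends of an edge $xy$ lie in two different root cells with probability $O(\lambda\,\ell(x,y))$.
\end{lemma}
\begin{proof}
Call step $i$ \emph{critical} if $x$ and $y$ are both uncovered at its start and some source is within $d_i$-distance $9$ of $x$. The first step that covers $x$ or $y$ is critical. Every vertex of a source of step $i$ is within distance $1$ of a vertex covered by the end of that step. So a critical step $i$ forces $\tau(x)\le i+10$, and there are at most eleven critical steps.

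Condition on the history before a critical step $i$. It suffices to bound the probabilities of two events.

The first event is that the step covers exactly one of $x$ and $y$. The function $f_i-h$ is $2$-Lipschitz on $\Gamma_i$. So this has probability at most $2\ell(x,y)$ over the choice of $\zeta_i$.

The second event is that $x$ and $y$ are given to different young sources. Let $N$ be the number of young sources within $d_i$-distance $9$ of $x$. Both winners are among them, and the two least of their values at $x$ differ by at most $2\ell(x,y)$. Each of these sources stems from a sample point in $A_i\cap\Ball(x,111)$. Different sources stem from different points, because a sample point is covered in the step in which it creates a source. By \eqref{eq:samples} and item 3 of Proposition~\ref{prop:cells}, we have $N=O(\beta^{112}\log n)$. Hence $N^{1/\lambda}=O(1)$, and Lemma~\ref{lem:shifts} bounds the probability by $O(\lambda\,\ell(x,y))$.
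\end{proof}

The second property gives a crude bound that holds for all paths at once.

\begin{lemma}\label{lem:crude}
With probability at least $1-1/n$, every path $P$ of length at most $1$ has $\hop(P)=O(\lambda^6\beta^{2/5})$ with respect to the cells.
\end{lemma}
\begin{proof}
Let $\sigma:=\beta^{-1/5}$ and $t:=\lceil10\log n\rceil$. There are at most $2n\lambda$ sources in all, and each shift exceeds $1-\sigma$ with probability $\sigma^\lambda\le n^{-5}$. By Lemma~\ref{lem:shifts} and a union bound, the following holds with probability at least $1-1/n$. In every step and at every vertex $x$ with $f_i(x)<\infty$, at most $t$ sources have value at most $f_i(x)+\sigma/\lambda$.

These sources include every source that wins within $d_i$-distance $\sigma/(2\lambda)$ of $x$. So at most $W:=t(2\lambda/\sigma+1)=O(\lambda^3\beta^{1/5})$ sources win on any path of length at most $1$ in $\Gamma_i$.

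By Proposition~\ref{prop:cells}, $P$ is covered within two consecutive steps $i$ and $i+1$. Walk along $P$. At each vertex covered in step $i$, jump to the last vertex of $P$ given to the same source in that step. There are at most $W$ jumps. They leave at most $W+1$ subpaths in $\Gamma_{i+1}$, and each of these meets at most $W$ cells. Hence $\hop(P)=O(W^2)$.
\end{proof}

\section{Proof of Small Expected Stretch}\label{sec:stretch}

The remaining task is to get past the relay cells on a path. If $P$ meets a relay cell, its \emph{core} is the subpath from its first to its last vertex in a relay cell. We will select some cores as \emph{shortcuts}. Given the shortcuts, let $\mathcal A$ be the unweighted graph on the cells in which two cells are adjacent if an edge of $\Gamma$ joins them or if they contain the two ends of a shortcut.

\begin{lemma}\label{lem:shortcuts}
For every outcome of the construction, there is a set of shortcuts at pairwise distance more than $1$ with the following property. Except for paths of total $\mu$-measure $O(\lambda^4/\beta)$, the two end cells of every core are at distance $O(\lambda)$ in $\mathcal A$.
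\end{lemma}
\begin{proof}
The two end cells of a core are relay cells whose birth steps differ by at most one. Let $i$ be the earlier of these steps, and let $i_0$ be the earlier birth step of their two origins. We call $(i,i_0)$ the \emph{class} of the core. Both origins are born by step $i-10$. Put $g:=i-i_0\in[10,\lambda]$ and $m:=\lceil2\lambda/g\rceil$.

For each class we maintain a bipartite graph, initially without edges. Its left side has a copy of every root cell born by step $i-10$. Its right side has a copy of every root cell born in step $i_0$. The two origins of a core in this class determine one node on each side.

Process the cores of the paths in the support of $\mu$ in any order.
\begin{itemize}
\item If its two nodes are already joined by a path of at most $4m$ edges, the core is \emph{served}.
\item Otherwise, if the core is at distance more than $1$ from all shortcuts chosen so far, in all classes, it becomes a shortcut. We add an edge between its two nodes, and the core is served.
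\item Otherwise the core \emph{fails}.
\end{itemize}
By item 4 of Proposition~\ref{prop:cells}, each end cell of a core is $O(g)$ hops from its origin. So each edge of the bipartite graph yields a walk of length $O(g)$ in $\mathcal A$. The end cells of a served core are therefore at distance $O(mg)=O(\lambda)$ in $\mathcal A$.

\begin{claim}
Class $(i,i_0)$ has at most $6\beta^{i-5}$ shortcuts.
\end{claim}
\begin{proof}
The bipartite graph is simple and has no cycle of at most $4m$ edges. At each left node, pair up the incident edges, leaving at most one unpaired. Regard each pair as an edge between two right nodes. A cycle of at most $2m$ such edges would give a closed trail of at most $4m$ edges in the bipartite graph, which is impossible. By Lemma~\ref{lem:girth}, the number of pairs is at most
\[
2\beta^{i_0(1+1/m)}\le2\beta^{i_0+g/2}=2\beta^{i-g/2}\le2\beta^{i-5}.
\]
The number of unpaired edges is at most the number of left nodes, which is at most $2\beta^{i-10}$.
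\end{proof}

A shortcut of class $(i,i_0)$ has an end $x$ with $\tau(x)=i$. If the core of $P$ is within distance $1$ of this shortcut, then $P$ starts in $\Ball(x,3)$. By item 3 of Proposition~\ref{prop:cells}, such paths have $\mu$-measure at most $2\nu(\Ball(x,3))\le8\beta^{4-i}\ln n$. There are at most $\lambda^2$ classes. So the paths whose cores fail have measure at most $48\lambda^2\ln n/\beta=O(\lambda^4/\beta)$.
\end{proof}

Because the shortcuts are far apart, we can contract all of them and lose only a constant factor elsewhere.

\begin{lemma}\label{lem:contract}
There is a partition of $V(\Gamma)$ into parts, each containing a foot and inducing a connected subgraph of diameter $O(1)$, with the following property. Vertices whose cells are at distance $a$ in $\mathcal A$ lie in parts that are $O(a+1)$ hops apart.
\end{lemma}
\begin{proof}
Take the spanning trees from Proposition~\ref{prop:cells}, and let every non-root vertex point to the next vertex towards its root. In each shortcut choose a vertex of least depth, its \emph{anchor}. Redirect the other vertices of the shortcut so that they point along the shortcut towards the anchor.

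Follow the pointers from any vertex. When we enter a shortcut, we move to its anchor, whose depth is at most that of the entry point. After leaving the anchor our depth is smaller than all depths in that shortcut, so we never return to it. Between two shortcuts the depth falls by more than $1$. We therefore reach a root after at most $101$ shortcuts and total length at most $201$. So the pointers form trees rooted at feet. These trees are the parts, and every shortcut lies within one part.

The original tree path from a vertex to the root of its cell meets at most $101$ shortcuts. Each of its vertices lies in the same part as one of these shortcuts or as that root. So the path meets at most $102$ parts. Thus any two vertices of one cell are $O(1)$ hops apart, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:band}]
Use the partition of Lemma~\ref{lem:contract}. It suffices to bound the distance in $\mathcal A$ between the end cells of $P$, in expectation over $P\sim\mu$ and the construction.

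Let $Z(P)$ be the number of edges of $P$ that join two different root cells. If $P$ has no core or its core is served, the distance is at most $Z(P)+O(\lambda)$. Lemma~\ref{lem:rootcuts} gives $\E[Z(P)]=O(\lambda)$.

When the event of Lemma~\ref{lem:crude} holds, the paths whose cores fail contribute $O(\lambda^4/\beta)\cdot O(\lambda^6\beta^{2/5})=O(1)$. The complementary event has probability at most $1/n$, and the distance never exceeds $n$. So the expectation is $O(\lambda)$, and some outcome achieves this bound.
\end{proof}

We now split $G$ into bands at random thresholds, as is done in the rounding of $0$-extension relaxations \cite{CKR05}.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Consider the finitely many connected $T$-minors in which each edge $st$ has length $d_G(s,t)$. By the minimax theorem, it suffices to show the following. For all weights $w_{st}\ge0$ with $\sum w_{st}d_G(s,t)=1$, one of these minors $H$ has $\sum w_{st}d_H(s,t)=O(\sqrt{\log k})$.

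Let $D(v):=d_G(v,T)$. For a Steiner point $v$, let $\pi(v)$ be the next vertex on a shortest path from $v$ to $T$. Draw $\theta$ uniformly from $[0,1)$, and put $\Delta_j:=2^{j+\theta}$ for $j\in\mathbb Z$. Let $\Gamma^j$ consist of the vertices with $\Delta_j\le D(v)<2\Delta_j$ and the edges between them of length at most $\Delta_j$. After dividing lengths by $\Delta_j$, this is a band with $h=D/\Delta_j-1$. Its feet are the vertices whose parents lie outside it.

Call an edge $e=xy$ of $G$ \emph{broken} if it belongs to no band, and let $D_e:=\max(D(x),D(y))$. If $\ell(e)<D_e/4$, then $e$ is broken only when its ends lie in different bands, which has probability $O(\ell(e)/D_e)$. So in all cases
\begin{equation}\label{eq:broken}
(\ell(e)+D_e)\cdot\Pr[e\text{ is broken}]=O(\ell(e)).
\end{equation}

Delete the broken edges from the canonical path between terminals $s$ and $t$. Each remaining nontrivial subpath $R$ lies in one band $\Gamma^j$ and follows a broken edge $e$ with $D_e\ge\Delta_j$. Split $R$ greedily into at most $2\ell(R)/\Delta_j+1$ paths of length at most $\Delta_j$, and give each of them weight $w_{st}\Delta_j$. Also give each deleted edge $e$ weight $w_{st}(\ell(e)+D_e)$. By \eqref{eq:broken}, the total weight over all pairs $s,t$ has expectation $O(1)$. Fix $\theta$ so that it is $O(1)$.

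Apply Lemma~\ref{lem:band} to each band, with $\mu$ proportional to the weights of its paths. If the band has no weight, use any $\mu$. Now define $f:V\to T$. Set $f(t):=t$ for $t\in T$, and process the bands in increasing order. For each part, choose a foot $z$ in it and map the whole part to $f(\pi(z))$. The fibers of $f$ are connected, and contracting them gives a $T$-minor $H$.

A vertex $v$ of $\Gamma^j$ is within distance $O(\Delta_j)$ of the vertex $\pi(z)$ chosen for its part. That vertex is a terminal or lies in a lower band. Summing a geometric series gives $d_G(v,f(v))=O(\Delta_j)=O(D(v))$. Hence a hop between adjacent parts of $\Gamma^j$ costs $O(\Delta_j)$ in $H$, and a broken edge $e$ costs $O(\ell(e)+D_e)$. By Lemma~\ref{lem:band},
\[
\sum w_{st}\,d_H(s,t)=O(\sqrt{\log n})=O(\sqrt{\log k}).\qedhere
\]
\end{proof}

\section{Tightness of the bounds}\label{sec:tight}

Following Chen and Tan \cite{CT24a}, we cover a random path in a cubic graph of large girth by the images of edges of the minor. The argument of \cite{CCCZ26} controls these images by using a terminal at every vertex. We have far fewer terminals, and we control the images by choosing a generic cubic graph instead. Set
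\[
g:=\Big\lfloor\frac{\log k}{10}\Big\rfloor,\qquad \rho:=\Big\lfloor\frac g{100}\Big\rfloor,\qquad b:=\Big\lfloor\frac{\rho}{40\alpha}\Big\rfloor,\qquad N:=2^bk .
\]
For $\alpha\le c\sqrt{\log k}$ we have $b=\Theta(\log k/\alpha)$.

McKay, Wormald and Wysocka \cite{MWW04} proved that if $2^{2g-1}=o(N)$, then a uniformly random cubic graph on $N$ vertices has girth greater than $g$ with probability $\exp\big(-\sum_{r=3}^g2^r/(2r)+o(1)\big)$. So at least $2^{-O(N)}N^{3N/2}$ labeled cubic graphs on $N$ vertices have girth greater than $g$. All edges have unit length.

A \emph{placement} in such a graph is a family of at most $N/\log N$ disjoint connected vertex sets $X$, each with an arbitrary vertex $p(X)$ called its \emph{position}. Suppose that an edge $e$ joins two of the sets, $X$ and $Y$, and that $1\le d_G(p(X),p(Y))\le\rho$. The \emph{segment} $\sigma_e$ is then the unique shortest path between $p(X)$ and $p(Y)$.

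\begin{lemma}\label{lem:generic}
Some cubic graph $G$ on $N$ vertices with girth greater than $g$ has the following property. For every placement and all $r,L\ge1$, the number of $r$-edge paths that lie in a segment of length at most $L$ is $O(rN+L^2N/\log N)$.
\end{lemma}
\begin{proof}
Call an edge $e$ \emph{twisted} if $\sigma_e$ is defined and $e\notin\sigma_e$. Call a set $E'$ of twisted edges \emph{free} if their segments are distinct and avoid $E'$.

We count the graphs that have a placement with a free set $E'$ of size $m$. There are at most $2^{O(N)}N^{3N/2-m}$ choices for $G-E'$, since it is a matching on a subset of the $3N$ half-edges. The sets $X$ are connected in $G-E'$, so there are $2^{O(N)}$ choices for them. There are at most $N^{N/\log N}=2^N$ choices for their positions.

It remains to pair up the $2m$ missing half-edges. Give each the position of the set that contains it. Since the segments are distinct, at most $3\cdot2^\rho$ missing half-edges have any one position. The positions of two partners are within distance $\rho$ in $G-E'$. So each missing half-edge has at most $9\cdot4^\rho\le N^{1/4}$ possible partners.

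In total there are at most $2^{O(N)}N^{3N/2-3m/4}$ such graphs. Hence, for a large constant $C$, we can choose $G$ so that no placement has a free set of size $\lceil CN/\log N\rceil$.

Fix a placement in $G$. Take one twisted edge for each segment of length at most $L$ that belongs to a twisted edge. Draw an arc from $e$ to $e'$ if $e'\in\sigma_e$. This digraph has no loops and has out-degree at most $L$. So a $1/(2L+1)$ fraction of its vertices form an independent set, which is a free set. Thus there are $O(LN/\log N)$ such segments, and they contain $O(L^2N/\log N)$ paths with $r$ edges.

Now let $e=xy$ be an edge with $e\in\sigma_e$, where $x\in X$ and $y\in Y$. At most $r$ of the $r$-edge subpaths of $\sigma_e$ contain $e$, which gives $O(rN)$ paths in all. Every other subpath lies on the shortest path from $p(X)$ to $x$ or on that from $p(Y)$ to $y$.

Let $U_X$ be the union of the shortest paths from $p(X)$ to the vertices of $X\cap\Ball(p(X),\rho)$. An $r$-edge subpath of one of these paths is determined by $X$ and by its end farther from $p(X)$. So it suffices to show that $\sum_X|U_X|=O(N)$.

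The set $\Ball(p(X),2\rho)$ induces a tree. Let $K$ be a component of $G[X\cap\Ball(p(X),2\rho)]$ that meets $\Ball(p(X),\rho)$. It contributes at most $|K|+\rho$ vertices to $U_X$. Since $X$ is connected, either $K=X$ or $|K|\ge\rho$. Hence $|U_X|\le2|X|+\rho$, and these bounds sum to at most $3N$.
\end{proof}

Fix this graph $G$. Take a maximal set of vertices with pairwise distances greater than $2b$. The balls of radius $b$ around them are disjoint, so there are at most $N/2^b=k$ of them. Extend this set arbitrarily to a set $T$ of $k$ terminals.

The edge lengths of a terminal minor are arbitrary, so its Steiner points have no given location in $G$. The next lemma finds locations for them. A related projection is used in \cite{CT24b}.

\begin{lemma}\label{lem:positions}
Let $H$ be a terminal minor of $G$, and let $W$ be the set of its vertices within $d_H$-distance $\rho$ of $T$. There is a map $p:W\to V$ that fixes $T$ and satisfies $d_G(p(x),p(y))\le\lceil2d_H(x,y)\rceil$ for all $x,y\in W$.
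\end{lemma}
\begin{proof}
The inequality holds on $T$. We extend $p$ to one vertex $x$ at a time. Let $t$ be a terminal with $d_H(x,t)\le\rho$. For each vertex $y$ that is already placed and has $d_H(x,y)\le7\rho$, consider $\Ball(p(y),\lceil2d_H(x,y)\rceil)$. By the triangle inequality these balls intersect pairwise. One of them is centered at $t$, so all of them lie in $\Ball(t,30\rho)$, which induces a tree. Pairwise intersecting subtrees of a tree have a common vertex. Let $p(x)$ be such a vertex.

Now let $y$ be a placed vertex with $d_H(x,y)>7\rho$, and let $t'$ be a terminal with $d_H(y,t')\le\rho$. Then
\[
d_G(p(x),p(y))\le4\rho+d_G(t,t')\le4\rho+d_H(t,t')\le6\rho+d_H(x,y)\le2d_H(x,y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $Q$ be a uniformly random path with $5b$ edges, and let $P$ consist of its middle $b$ edges. Let $t$ and $t'$ be terminals within distance $2b$ of the two ends of $Q$. Then $d_G(t,t')\le9b$. In the tree induced by $\Ball(t,2\rho)$, the path from $t$ to $t'$ contains $P$.

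Suppose that a random terminal minor has expected stretch $\alpha$ and almost surely has at most $2^{b/2}k=2^{-b/2}N$ vertices. By averaging and Markov's inequality, some minor $H$ of this size satisfies
\begin{equation}\label{eq:short}
\Pr_Q\big[d_H(t,t')\le18\alpha b\big]\ge\tfrac12 .
\end{equation}
For large $k$ we have $2^{b/2}\ge\log N$. So the branch sets of $W$, with the positions from Lemma~\ref{lem:positions}, form a placement.

Let $r_0$ be a large constant. Call an edge of $G$ \emph{near} if one of its ends is within distance $144\alpha r_0$ of a position. Call a path with $r>r_0$ edges \emph{cheap} if it lies in a segment of length at most $144\alpha r$. Let $Z$ be the number of edges of $P$ that are near or lie in a cheap subpath of $P$. We bound $\E[Z]$ in two ways.

Suppose that the event in \eqref{eq:short} occurs, and take a shortest path from $t$ to $t'$ in $H$. Since $36\alpha b\le\rho$, the positions of its vertices lie in $\Ball(t,\rho)$, and consecutive distinct positions are joined by segments. These segments form a walk from $t$ to $t'$ inside $\Ball(t,2\rho)$, so they cover $P$.

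A segment with at least two edges is at most four times as long as the corresponding edge of $H$. So such segments have total length at most $72\alpha b$. Consequently, the segments $\sigma$ with $|\sigma|>144\alpha\,|\sigma\cap P|$ cover at most $b/2$ edges of $P$, where $|\cdot|$ counts edges. Any other edge of $P$ lies in a segment $\sigma$ with $|\sigma|\le144\alpha\,|\sigma\cap P|$. If that edge is not near, then $|\sigma|>144\alpha r_0$, and so the path $\sigma\cap P$ is cheap. Thus $Z\ge b/2$, and \eqref{eq:short} gives $\E[Z]\ge b/4$.

On the other hand, each edge of $P$ is a uniformly random edge of $G$. It is near with probability $O(2^{144\alpha r_0-b/2})$. Each $r$-edge subpath of $P$ is uniform among the $3\cdot2^{r-2}N$ paths with $r$ edges. Since $\alpha^2\le\log N$, Lemma~\ref{lem:generic} shows that $O(r^2N)$ of these are cheap. An edge of $P$ lies in at most $r$ subpaths with $r$ edges. Therefore
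\[
\frac{\E[Z]}{b}=O\Big(2^{144\alpha r_0-b/2}+\sum_{r>r_0}r^32^{-r}\Big).
\]
We have $b=\Omega(\alpha/c^2)$. Choosing first $r_0$ large and then $c$ small makes the right side less than $1/4$, a contradiction. So with positive probability the minor has more than $2^{b/2}k$ vertices. For small $c$ this is at least $k^{1+c/\alpha}$.
\end{proof}

\paragraph{AI Disclosure.} The proofs and the text of this manuscript were produced by an AI system.

\end{document}
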